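\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\vep}{\varepsilon}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\title{Ergodicity of logarithmic cocycles over every ergodic IET}
\author{Claude}
\date{Autonomous unpublished manuscript}

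\begin{document}
\maketitle

\begin{abstract}
We study real skew-products over an interval exchange transformation (IET) that is only assumed to be ergodic. A zero-mean cocycle with logarithmic singularities gives an ergodic skew-product as soon as the constants in front of the logarithms, on one side of the discontinuities, satisfy no linear relation with non-negative integer coefficients. As a condition on the set of values of the constants, this is optimal: otherwise the cocycle can be a coboundary. This answers a question of Fayad and Lema\'nczyk. For odd cocycles over symmetric IETs, with arbitrary non-trivial constants, we prove ergodicity under an explicit condition on the IET that fails only on a set of Hausdorff codimension $1/2$ (for four or more intervals), and we show that some such condition is needed.
\end{abstract}

\section{Introduction}

Let $T$ be an interval exchange transformation (IET) of $I=[0,1)$ and let $\varphi:I\to\R$ be integrable. The \emph{skew-product}
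\[
T_\varphi(x,y)=(Tx,\,y+\varphi(x)),\qquad (x,y)\in I\times\R,
\]
preserves Lebesgue measure, which is infinite. Its $n$-th iterate moves the fibre over $x$ by the Birkhoff sum $S_n\varphi(x)=\sum_{0\le j<n}\varphi(T^jx)$. For $T_\varphi$ to be ergodic, $T$ must be ergodic and $\varphi$ must have zero mean. In this paper we ask when these two conditions are sufficient for a cocycle $\varphi$ with logarithmic singularities. Ergodicity always refers to Lebesgue measure.

\subsection{Ergodicity of cocycles with logarithmic singularities}

Let $u_1<\dots<u_{d-1}$ be the discontinuities of $T$. We consider cocycles that behave like $c_i^{\pm}\log|x-u_i|$ as $x\to u_i^\pm$; see Definition~\ref{def:log} for the regularity and for the treatment of the endpoints of $I$.

Over rotations, Fr\k{a}czek and Lema\'nczyk \cite{FrLe} proved ergodicity for one symmetric singularity and every irrational angle, and Fayad and Lema\'nczyk \cite{FL} for one asymmetric singularity and almost every angle. In \cite[\S1.4]{FL} they posed the general problem: \emph{if $T$ is an ergodic IET and $\varphi$ is a smooth zero-mean cocycle with logarithmic singularities at the discontinuities of $T$, is $T_\varphi$ ergodic?}

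Later work imposes Diophantine conditions on $T$ and additional structure on $\varphi$. Fr\k{a}czek and Ulcigrai treated IETs of periodic type \cite{FU1} and then almost every IET \cite{FU2}, for symmetric singularities and after subtracting a piecewise constant correction. Berk, Trujillo and Ulcigrai \cite{BTU} proved ergodicity for almost every symmetric IET and every cocycle with non-trivial symmetric singularities that is odd on each exchanged interval. Berk, Fr\k{a}czek and Trujillo \cite{BFT} treated odd, piecewise monotone cocycles with asymmetric or non-logarithmic singularities, again over almost every symmetric IET. Results without a Diophantine condition are known for two related questions: for the linear cocycle over symmetric IETs \cite{BTW}, and for weak mixing of special flows \cite{KOZ}.

Our first result needs no Diophantine condition, no symmetry and no correction. Call a family of real numbers \emph{non-resonant} if no non-empty finite sum of its members, with repetitions allowed, is zero. Non-zero numbers of one sign are non-resonant, and so are rationally independent numbers.

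\begin{theorem}[Ergodicity of non-resonant cocycles]\label{thm:main}
Let $T$ be any ergodic IET and let $\varphi$ be a cocycle with logarithmic singularities. Assume that at least one of the families $(c_i^+)_{1\le i<d}$ and $(c_i^-)_{1\le i<d}$ is non-resonant. Then $T_\varphi$ is ergodic if and only if $\int_I\varphi=0$.
\end{theorem}

The Keane condition is not assumed, and the constants on the other side of the discontinuities are arbitrary. Without non-resonance the statement is false. In the next theorem $C_i^+$ and $C_i^-$ are the constants at the left and right ends of the $i$-th exchanged interval.

\begin{theorem}[Logarithmic coboundaries]\label{thm:cob}
Let $d\ge3$ and let $C_1^\pm,\dots,C_d^\pm$ be real numbers with $\sum_iC_i^+=\sum_iC_i^-=0$. There exist a symmetric IET $T$ on $d$ intervals, ergodic and satisfying the Keane condition, and a zero-mean cocycle $\varphi$ with logarithmic singularities having these constants, such that
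\[
\varphi=h\circ T-h\qquad\text{for some measurable }h:I\to\R.
\]
In particular, $T_\varphi$ is not ergodic. In \eqref{eq:log} one can take $B_i^\pm=0$ and $g$ of class $C^\infty$ on the closure of each interval. If $C_i^-=-C_i^+$ for all $i$, one can also take $\varphi$ odd.
\end{theorem}

For example, take $d=3$, $C^+=(0,1,-1)$ and $C^-=(1,-1,0)$. The cocycle is singular on both sides of both discontinuities, and $T$ is even uniquely ergodic, being a minimal exchange of three intervals. So the problem of Fayad and Lema\'nczyk has a negative answer in general. The two theorems together determine exactly which values of the constants force a positive answer in the class of Definition~\ref{def:log}.

\begin{corollary}[Optimality of non-resonance]\label{cor:iff}
For non-empty sets $V^+,V^-\subseteq\R$ the following are equivalent.
\begin{enumerate}
\item $T_\varphi$ is ergodic for every ergodic IET $T$ and every zero-mean cocycle $\varphi$ with logarithmic singularities such that $c_i^+\in V^+$ and $c_i^-\in V^-$ for all $i$.
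\item At least one of $V^+$ and $V^-$ is non-resonant.
\end{enumerate}
\end{corollary}

The cocycles of \cite{BTU} satisfy $\sum_iC_i^+=\sum_iC_i^-=0$. Theorem~\ref{thm:cob} therefore shows that, for every $d\ge3$ and every admissible choice of constants, ``almost every'' cannot be replaced by ``every ergodic'' in the main theorem of \cite{BTU}. It can, however, be replaced by a weak explicit condition. Let $\vep_n=\vep_n(T)$ be the length of the shortest interval into which the points $T^{-j}u_i$, $0\le j<n$, cut $I$. Consider the condition
\begin{equation}\label{eq:D}
\limsup_{N\to\infty}\frac1{\log N}\sum_{n=1}^N\vep_n(T)>0.
\end{equation}

\begin{theorem}[Ergodicity of odd cocycles]\label{thm:odd}
Let $T$ be a symmetric IET on $d\geq2$ intervals that satisfies the Keane condition and \eqref{eq:D}. Then $T_\varphi$ is ergodic for every odd cocycle $\varphi$ with non-trivial logarithmic singularities, symmetric or not.

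These hypotheses on $T$ hold for almost every length vector. For $d\ge4$, the set of length vectors in the $(d-1)$-dimensional simplex for which they fail has Hausdorff dimension exactly $d-\frac32$.
\end{theorem}

This contains the main theorem of \cite{BTU}. The number $d-\frac32$ is also the dimension of the set of symmetric IETs that are not uniquely ergodic \cite{AC,CM}. Hence no hypothesis that implies unique ergodicity has an exceptional set of smaller dimension.

We do not characterize the individual pairs $(T,\varphi)$ with resonant constants for which $T_\varphi$ is ergodic, and we do not know whether oddness can be dropped from Theorem~\ref{thm:odd}.

\subsection{Ergodicity of extensions of locally Hamiltonian flows}

Let $(\phi_t)$ be a $C^\infty$ area-preserving flow on a closed oriented surface $M$, with non-degenerate fixed points. A function $f\in C^\infty(M)$ defines the extension
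\[
\phi^f_t(x,y)=\Big(\phi_t(x),\ y+\int_0^tf(\phi_s(x))\,ds\Big).
\]
The ergodic extensions found in \cite{FL,FU2,BTU,BFT} are extensions of typical flows, and in genus at least two $f$ is subject to symmetry or to further linear conditions. Theorem~\ref{thm:main} applies to every ergodic flow, with or without saddle connections.

\begin{corollary}\label{cor:flows}
Let $M'$ be a minimal component on which the flow is ergodic for the area. Let $p_1,\dots,p_s$, with $s\ge1$, be the saddles in the closure of $M'$, and let $\pm\mu_j$, $\mu_j>0$, be the eigenvalues at $p_j$. If $f$ has zero mean on $M'$ and the numbers $f(p_j)/\mu_j$ are non-resonant, then $(\phi_t^f)$ is ergodic on $M'\times\R$.
\end{corollary}

This applies, for instance, whenever $f$ is positive at all the saddles.

\subsection{Outline of the proofs}

If $T_\varphi$ is not ergodic, there are $\eta>0$ and a set $A$ of positive measure such that Birkhoff sums between two visits to $A$ never have absolute value close to $\eta$. We do not try to bound Birkhoff sums on rigidity sets, as is done in \cite{FU2,BTU}. Instead we take a return supplied by Atkinson's recurrence theorem: $x$ and $T^nx$ are density points of $A$ and $S_n\varphi(x)$ is small. We have no control on $n$. We then move $x$ to the left until $|S_n\varphi|$ reaches $\eta$, which must happen because $S_n\varphi$ blows up at the end of its interval of continuity. If $|S_n\varphi|$ stays close to $\eta$ on a definite proportion of the interval travelled, the density of $A$ gives a contradiction.

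Section~\ref{sec:nonres} proves this last property. The singular points of $S_n\varphi$ form well separated arithmetic progressions. This lets us compare its third derivative with a meromorphic function having boundedly many nearby poles, and non-resonance prevents that function from vanishing. When the orbit is extremely close to a periodic one, we work with the period in place of $n$.

Theorem~\ref{thm:odd} is proved in Section~\ref{sec:odd}. We use the cancellation at the centre of symmetry from \cite{CFKU,BTU}, and a Borel--Cantelli argument of the kind introduced in \cite{FL} and adapted to odd cocycles in \cite{BFT}. The counterexamples are built in Section~\ref{sec:cob} by fast periodic approximation, following the methods of Katok and Stepin \cite{KS} and of Anosov and Katok \cite{AK}.

\section{Preliminaries and reduction}

Throughout, $C$ denotes large and $\kappa$ small positive constants, which may change from line to line.

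\subsection{Basic definitions}

\subsubsection{Interval exchange maps}

Let $0=u_0<u_1<\dots<u_d=1$ with $d\ge2$, and put $I_i=[u_{i-1},u_i)$ and $\lambda_i=|I_i|$. The IET $T$ rearranges the intervals $I_i$ by translations, according to an irreducible permutation. We call $u_1,\dots,u_{d-1}$ its \emph{discontinuities}, even if $T$ happens to be continuous at some of them. Exactly one of them satisfies $Tu_i=0$, and exactly one satisfies $T(u_i^-)=1$. The \emph{Keane condition} says that $T^mu_i\ne u_j$ for all $m\ge1$ and $1\le i,j<d$. It implies minimality \cite{Ke}.

Let $\cP_n$ be the partition of $I$ according to the intervals $I_i$ visited at times $0,\dots,n-1$. Its atoms are intervals, whose left endpoints form the set
\[
E_n=\{0\}\cup\{T^{-j}u_i:\ 0\le j<n,\ 1\le i<d\}.
\]
On each atom, $T^j$ is a translation for $0\le j\le n$. The shortest atom has length $\vep_n$. If $T$ is ergodic, almost every orbit is dense, so no interval stays inside an atom for all $n$. Thus the atoms containing a given point shrink to it.

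The IET is \emph{symmetric} if it reverses the order of the intervals. In that case let $\cI(x)=1-x$. Away from the points $u_i$, the map $\cJ=\cI\circ T$ reflects each $I_i$ about its midpoint. Hence $\cI T\cI=T^{-1}$ off a finite set.

\subsubsection{Cocycles with logarithmic singularities}

\begin{definition}[Logarithmic cocycles]\label{def:log}
A cocycle $\varphi$ has \emph{logarithmic singularities} if on each $I_i$
\begin{equation}\label{eq:log}
\varphi(x)=\big(C_i^++B_i^+(x-u_{i-1})\big)\log(x-u_{i-1})+\big(C_i^-+B_i^-(u_i-x)\big)\log(u_i-x)+g(x),
\end{equation}
where $C_i^\pm,B_i^\pm\in\R$ and $g$ is absolutely continuous on $I_i$, with $g'$ of bounded variation. For $1\le i<d$ we put
\[
c_i^+=\begin{cases}C_{i+1}^++C_1^+&\text{if }Tu_i=0,\\ C_{i+1}^+&\text{otherwise,}\end{cases}
\qquad
c_i^-=\begin{cases}C_i^-+C_d^-&\text{if }T(u_i^-)=1,\\ C_i^-&\text{otherwise.}\end{cases}
\]
The singularities are \emph{non-trivial} if some $c_i^\pm$ is non-zero. If $T$ is symmetric, $\varphi$ is \emph{odd} if $\varphi\circ\cJ=-\varphi$.
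\end{definition}

The class used in \cite{BTU} is contained in the case $B_i^\pm=0$. The additional terms are needed for cocycles coming from flows. The class in \cite{FL} is defined by the asymptotics of $\varphi''$ alone; it allows rougher remainders than ours, and it contains the example given after Theorem~\ref{thm:cob}. For an odd cocycle $C_i^-=-C_i^+$, so non-triviality means that some $c_i^+$ is non-zero, as in \cite{BTU}.

Write $\varphi=\varphi_0+g$ and $\|x\|=\min_{0\le i\le d}|x-u_i|$. Then
\begin{equation}\label{eq:bounds}
|\varphi(x)|\le C\big(1+\big|\log\|x\|\big|\big),\qquad |\varphi'(x)|\le C\|x\|^{-1},\qquad |\varphi_0^{(k)}(x)|\le C\|x\|^{-k}\quad(k=2,3).
\end{equation}
Let $W$ be an interval inside an atom of $\cP_n$, and suppose that no point lies in more than $m$ of the intervals $T^jW$, $0\le j<n$. Then
\begin{equation}\label{eq:var}
\Var_W(S_ng)'\le Cm,\quad\text{so that}\quad S_ng=(\text{an affine function})+O(m|W|)\ \text{ on }W.
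\end{equation}

\subsubsection{Essential values and recurrence}

We use the theory of essential values from \cite{Sch} in the following form.

\begin{lemma}[Forbidden values]\label{lem:forbidden}
Let a countable group act on $I\times\R$ by measure-preserving maps $(x,y)\mapsto(\gamma x,y+\beta(\gamma,x))$. Suppose that the action is ergodic on $I$ but not on $I\times\R$. Then, for every sufficiently small $\eta>0$, every subset of $I$ of positive measure contains a set $A$ of positive measure such that
\begin{equation}\label{eq:forbidden}
x\in A\ \text{ and }\ \gamma x\in A\quad\Longrightarrow\quad|\beta(\gamma,x)|\notin[\eta/2,2\eta].
\end{equation}
\end{lemma}

\begin{proof}
The essential values form a closed subgroup of $\R$, which is proper because the action is not ergodic \cite{Sch}. So for small $\eta$ no point of $K=\{t:\eta/2\le|t|\le2\eta\}$ is an essential value. By definition, for each $t\in K$ there are $\epsilon>0$ and a set $B$ of positive measure such that $|\beta(\gamma,x)-t|\ge2\epsilon$ whenever $x,\gamma x\in B$.

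By ergodicity, every set of positive measure contains a set $A_1$ of positive measure such that, for some $\gamma_0$, we have $\gamma_0A_1\subseteq B$ and $\beta(\gamma_0,\cdot)$ varies by less than $\epsilon$ on $A_1$. The cocycle identity gives $|\beta(\gamma,x)-t|\ge\epsilon$ whenever $x,\gamma x\in A_1$. Cover $K$ by finitely many of the intervals $(t-\epsilon,t+\epsilon)$ and repeat this construction once for each.
\end{proof}

We also use Atkinson's theorem \cite{At}. If $T$ is ergodic and $\int\varphi=0$, then for every measurable $A$ and $\epsilon>0$, almost every $x\in A$ satisfies $T^nx\in A$ and $|S_n\varphi(x)|<\epsilon$ for infinitely many $n\geq1$. If $\int\varphi\ne0$, then $T_\varphi$ is dissipative by Birkhoff's theorem, and hence not ergodic.

\subsection{From extensions to skew-products}

\begin{proof}[Proof of Corollary~\ref{cor:flows} from Theorem~\ref{thm:main}]
Incoming separatrices are dense in $M'$. So we can choose a transversal arc in $M'$ such that the forward orbit of each endpoint converges to a saddle without meeting the interior of the arc. Identify the arc with $I$ using the invariant transverse measure. The return map is an ergodic IET $T$. Let $\varphi(x)$ be the integral of $f$ along the orbit of $x$ until its return. Then $\int\varphi=0$, and the extension is ergodic if and only if $T_\varphi$ is (see \cite{FU1,FU2} for this standard reduction).

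By the Morse lemma, near a saddle $p_j$ there are coordinates on $[-1,1]^2$ in which the vector field is $V^{-1}(x\partial_x-y\partial_y)$, with $V>0$ smooth and $V(0)=1/\mu_j$. A passage along the curve $xy=t>0$ contributes $K_{fV}(t)$ to $\varphi$, where
\[
K_G(t)=\int_t^1G(x,t/x)\,\frac{dx}{x}.
\]
The other quadrants are analogous. Writing $G=G(0)+xG_1(x)+yG_2(y)+xyG_3(x,y)$ gives
\[
K_G(t)=-G(0)\log t+(\text{smooth})+tK_{G_3}(t).
\]
Apply this twice. For smooth $G$, the second derivative of $t^2K_G(t)$ is $O(1+|\log t|)$, which is integrable. Hence $\varphi$ has the form \eqref{eq:log}, and each passage near $p_j$ adds $-f(p_j)/\mu_j$ to the corresponding constant $C_i^\pm$.

By the choice of endpoints, the points just to the right of a discontinuity $u_i$ pass near a saddle before returning, unless $Tu_i=0$. The points just to the right of $0$ also pass near a saddle before returning. Thus each $c_i^+$ is a non-empty sum of numbers $-f(p_j)/\mu_j$. So $(c_i^+)$ is non-resonant, and Theorem~\ref{thm:main} applies.
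\end{proof}

\section{Non-resonant cocycles}\label{sec:nonres}

In this section $T$ is ergodic. After conjugating by $x\mapsto1-x$ if necessary, we assume that $(c_i^+)$ is non-resonant. Let
\[
\psi(x)=(C_1^++B_1^+x)\log x+\big(C_d^-+B_d^-(1-x)\big)\log(1-x).
\]
Adding $\psi\circ T-\psi$ to $\varphi$ changes neither the mean of $\varphi$ nor the ergodicity of $T_\varphi$, and it moves the singularities at $0$ and $1$ to their preimages. So we may assume that
\begin{equation}\label{eq:normal}
\varphi(x)=\sum_{i=1}^{d-1}\big(c_i^\pm+b_i^\pm(x-u_i)\big)\log|x-u_i|+g(x).
\end{equation}
Here the sign in the $i$-th term is that of $x-u_i$, and $g$ has the same regularity as before.

\subsection{Structure of close returns}

\begin{lemma}[Close returns]\label{lem:chains}
Let $J$ be the interior of an atom of $\cP_n$, and write $T^jw=w+t_j$ for $w\in J$ and $0\le j\le n$. Let $\mathcal N=\{1\le k\le n:|t_k|<|J|/2\}$. Put $q=\min\mathcal N$, or $q=n$ if $\mathcal N$ is empty, and put $\delta=t_q$. Then $\delta\ne0$, every element of $\mathcal N$ is a multiple of $q$, and
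\[
t_{j+q}=t_j+\delta\quad(0\le j\le n-q),\qquad|t_i-t_j|\ge|J|/2\quad(i\not\equiv j\bmod q).
\]
\end{lemma}

\begin{proof}
By ergodicity $t_k\ne0$ for $k\ge1$. Let $0\le j<j+k\le n$. If $|t_k|<|J|$, then some $w\in J$ has $T^kw\in J$. If $|t_{j+k}-t_j|<|J|$, then $T^{j+k}J$ meets $T^jJ$, and the same conclusion follows from injectivity. In both cases
\begin{equation}\label{eq:additive}
t_{j+k}=t_j+t_k.
\end{equation}

We claim that the numbers $t_k$, $k\in\mathcal N$, all have the same sign. Suppose that $t_k=\alpha>0$ and $t_{k'}=-\alpha'<0$, with $k,k'\in\mathcal N$. Let $x_0$ be the midpoint of $J$. The images $T^k[x_0-\alpha',x_0)$ and $T^{k'}[x_0,x_0+\alpha)$ tile $[x_0-\alpha',x_0+\alpha)$. Hence
\[
\bigcup_{0\le j<k}T^j[x_0-\alpha',x_0)\ \cup\bigcup_{0\le j<k'}T^j[x_0,x_0+\alpha)
\]
is an invariant set. It has positive measure and lies at a positive distance from the discontinuities. This contradicts ergodicity and proves the claim.

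If $k\in\mathcal N$ and $k>q$, the claim gives $|t_k-t_q|<|J|/2$, so $k-q\in\mathcal N$ by \eqref{eq:additive}. By induction $q$ divides $k$. The remaining assertions follow from \eqref{eq:additive}.
\end{proof}

Put $p=\lfloor n/q\rfloor$. By the lemma, the numbers $t_j$, $0\le j<n$, split into arithmetic progressions of step $|\delta|$, each with $p$ or $p+1$ terms. We call them \emph{chains}. A chain with more than one term has step less than $|J|/2$, so the convex hulls of different chains are at distance at least $|J|/2$. Define
\[
m(\ell)=\min\big\{p,\ \max\{1,\ell/|\delta|\}\big\}.
\]
Then
\begin{equation}\label{eq:count}
\text{an interval of length $\ell\le|J|$ contains at most $6m(\ell)$ of the numbers $t_j$, $0\le j<n$.}
\end{equation}

\subsection{Estimates of Birkhoff sums near a return}

Fix $\eta>0$. A sequence of triples $(n,J,x)$, whose index we omit, is \emph{admissible} if $J=(a,b)$ is the interior of an atom of $\cP_n$ and
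\[
a>0,\qquad|J|\to0,\qquad x\in J,\qquad|S_n\varphi(x)|\le\eta/2.
\]
Constants may depend on the sequence, but not on its index.

Let $F$ be the restriction of $S_n\varphi$ to $J$. Let $\Sigma_i=\{u_i-t_j:0\le j<n\}$, and let $\Sigma$ be the disjoint union of $\Sigma_1,\dots,\Sigma_{d-1}$. Each $\Sigma_i$ avoids $J$ and splits into chains, each of which lies on one side of $J$. By \eqref{eq:normal},
\[
F=\Lambda+S_ng,\qquad\Lambda(w)=\sum_{s\in\Sigma}\big(c_s+b_s(w-s)\big)\log|w-s|.
\]
For $s\in\Sigma_i$, the pair $(c_s,b_s)$ is $(c_i^+,b_i^+)$ if $s\le a$ and $(c_i^-,b_i^-)$ if $s\ge b$.

Since $a\in E_n\setminus\{0\}$, the point $a$ belongs to at least one $\Sigma_i$. The coefficient of $\log(w-a)$ in $F$ is therefore a non-empty sum of numbers $c_i^+$, which is non-zero. So $F$ is unbounded near $a$, and we can define
\[
z=\max\{w\in(a,x):|F(w)|=\eta\},\qquad\rho=x-z.
\]
Note that $|F|\le\eta$ on $[z,x]$.

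\begin{proposition}[Slow exit from a strip]\label{prop:exit}
Suppose that $\rho\,m(\rho)$ is bounded along an admissible sequence. Then there is $\kappa\in(0,1)$ such that, along a subsequence,
\[
3\eta/4\le|F|\le\eta\quad\text{on }[z,z+\kappa\rho].
\]
\end{proposition}

\begin{proof}
We pass to subsequences freely. Put $D=x-a$ and $m=m(D)$. We use the coordinate $\zeta=(w-a)/D$, in which $(a,x)$ becomes $(0,1)$. We regard
\[
\Lambda'''(w)=\sum_{s\in\Sigma}\Big(\frac{2c_s}{(w-s)^3}-\frac{b_s}{(w-s)^2}\Big)
\]
as a function of $w\in\C$.

\step{The limit of the third derivative.}
Consider the signed measure that gives mass $c_s/m$ to the point $(s-a)/D$ for each $s\in\Sigma$. By \eqref{eq:count}, its variation on unit intervals is uniformly bounded. So we may assume that it converges vaguely to a signed measure $\mu$, which obeys the same bound and vanishes on $(0,1)$. The terms containing $b_s$ carry an extra factor $D\to0$ after rescaling. Therefore
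\begin{equation}\label{eq:limit}
\frac{D^3}{m}\Lambda'''(a+D\zeta)\longrightarrow\cH(\zeta):=\int\frac{2\,d\mu(t)}{(\zeta-t)^3}
\end{equation}
locally uniformly on the domain $(\C\setminus\R)\cup(0,1)$.

We show that $\mu\ne0$. Suppose first that $m$ is bounded. Then each bounded interval contains boundedly many of the rescaled points, so $\mu$ has discrete support. Moreover, $\mu(\{0\})$ is a positive multiple of $\sum_ik_ic_i^+$, where $k_i\ge0$ is the number of rescaled points of $\Sigma_i$ that tend to $0$. Not all $k_i$ vanish, because $a\in\Sigma$. By non-resonance $\mu(\{0\})\ne0$, and $\cH$ has a triple pole at $0$.

Suppose now that $m\to\infty$. Then $p\to\infty$ and the rescaled step $|\delta|/D$ tends to $0$. For each $i$, at most one rescaled chain of $\Sigma_i$ meets $(-\frac12,0]$. Let $S$ be the set of $i$ for which the right end of this chain tends to $0$. It is non-empty, again because $a\in\Sigma$. The other indices do not contribute to $\mu$ near $0$. The chains with $i\in S$ coincide up to one point and a translation tending to $0$. So their counting measures, divided by $m$, have a common limit $\nu$ near $0$. For small $\epsilon$, such a chain has at least $\min\{p,\epsilon D/|\delta|\}\ge\epsilon m$ points within $\epsilon$ of its right end. Thus $\nu([-\epsilon,0])\ge\epsilon$. Near $0$ we have $\mu=\big(\sum_{i\in S}c_i^+\big)\nu$, which is non-zero by non-resonance.

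In both cases $\cH\not\equiv0$. Indeed, by Stieltjes inversion the jump of $\cH$ across $\R$ is a non-zero multiple of the distribution $\mu''$. If $\mu''=0$, then $\mu$ has an affine density that vanishes on $(0,1)$, so $\mu=0$.

\step{The exit point is far from the singularity.}
We claim that $z-a\ge\kappa D$. Otherwise we may assume that $(z-a)/D\to0$. By \eqref{eq:var} and \eqref{eq:count}, $\Lambda/m$ is within $\eta/m+O(D)$ of an affine function on $[z,x]$. Let $\widetilde\cH$ be a function on $(0,1)$ with third derivative $\cH$. By \eqref{eq:limit}, all third finite differences of $\widetilde\cH$ are bounded by $8\lim\eta/m$. If $m\to\infty$, this gives $\cH\equiv0$, which is false. If $m$ is bounded, it contradicts $\widetilde\cH(\zeta)\sim\mu(\{0\})\log\zeta$ as $\zeta\to0$. The claim follows.

Let $W=[z,z+\rho/2]$. By the claim, $W$ is at distance at least $\kappa\rho$ from the convex hull of every chain in $\Sigma$. By \eqref{eq:var}, \eqref{eq:count} and the hypothesis on $\rho\,m(\rho)$, there is an affine function $\ell$ such that
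\begin{equation}\label{eq:affine}
|(S_ng-\ell)'|\le C/\rho\qquad\text{and}\qquad|\Lambda+\ell|\le C\qquad\text{on }W.
\end{equation}
It suffices to prove that
\begin{equation}\label{eq:third}
|\Lambda'''|\le C\rho^{-3}\quad\text{on }W.
\end{equation}
Indeed, \eqref{eq:affine}, \eqref{eq:third} and Taylor's formula give $|(\Lambda+\ell)'|\le C/\rho$ on $W$. Then $|F'|\le C/\rho$ on $W$, and the proposition follows from $|F(z)|=\eta$.

If $m(\rho)$ is bounded, \eqref{eq:third} is immediate from \eqref{eq:count}. So assume that $m(\rho)\to\infty$; then also $m\to\infty$.

\step{Replacing chains by integrals.}
In the formula for $\Lambda'''$, replace the sum over each chain by $|\delta|^{-1}$ times the integral in $s$ over the convex hull of that chain. This gives a rational function $R(w)$, real on $\R$, whose poles have order at most two and lie at the ends of the chains.

For one chain, the error is at most the supremum plus the total variation of the summand on the hull. This is $O(\dist(w,\text{hull})^{-3})$. For each $i$ the hulls are $|J|/2$-separated, and $|J|\ge D\geq\rho$. Summing over the chains gives
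\begin{equation}\label{eq:error}
|\Lambda'''-R|\le C\rho^{-3}\ \text{ on }W,\qquad
|(\Lambda'''-R)(a+D\zeta)|\le\frac{C}{D^3|\operatorname{Im}\zeta|^3}\ \text{ for }|\zeta|<3.
\end{equation}
Put $\widetilde R(\zeta)=D^3R(a+D\zeta)/m$. On the disc $|\zeta|<3$ we have $|\widetilde R|\le C|\operatorname{Im}\zeta|^{-3}$, and $\widetilde R\to\cH$ off the real axis.

\step{Bounding the number of zeros.}
Let $P(\zeta)=\prod_e(\zeta-e)^2$, where $e$ runs over the rescaled chain ends in $[-3,3]$. The degree of $P$ is bounded, so we may assume that $P$ converges to a monic polynomial $P_\infty$. The function $P\widetilde R$ is holomorphic on the disc. The subharmonic function $|P\widetilde R|^{1/4}$ is at most $C|\operatorname{Im}\zeta|^{-3/4}$, which is integrable. By the sub-mean value inequality, the functions $P\widetilde R$ are locally uniformly bounded. So they converge locally uniformly to a holomorphic function. This limit equals $P_\infty\cH$ off the real axis, so it is not identically zero. By Hurwitz's theorem,
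\[
P\widetilde R=QU,
\]
where $Q$ is a polynomial of bounded degree and $C^{-1}\le|U|\le C$ on $[0,1]$.

The roots of $P$ are at distance at least $\kappa\rho/D$ from the rescaled interval $W$. Hence $|P|$ varies by at most a bounded factor on that interval. It follows that on $W$ the function $|R|$ is comparable to the modulus of a polynomial of bounded degree. By Markov's inequality, there is an interval $W'\subseteq W$ with $|W'|\ge\kappa\rho$ on which $|R|\ge\kappa\sup_W|R|$.

Suppose that $\rho^3\sup_W|R|\to\infty$. By \eqref{eq:error}, $\Lambda'''$ then has constant sign on $W'$ and $\rho^3\inf_{W'}|\Lambda'''|\to\infty$. So the third finite difference of $\Lambda$ on $W'$, with step $|W'|/3$, is unbounded. This contradicts \eqref{eq:affine}. Thus $\rho^3\sup_W|R|$ is bounded, and \eqref{eq:third} follows from \eqref{eq:error}.
\end{proof}

\subsection{Final arguments for non-resonant cocycles}

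\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $\int\varphi=0$ and that $T_\varphi$ is not ergodic. Take $\eta$ and $A$ as in Lemma~\ref{lem:forbidden}. By the theorems of Lebesgue and Egorov, there is $A_0\subseteq A$ of positive measure on which the density of $A$ in small balls tends to $1$ uniformly. Call a sequence of intervals $H$ \emph{full} if $|H|\to0$ and $H$ lies within distance $C|H|$ of a point of $A_0$. For such a sequence $|A\cap H|/|H|\to1$. Hence, by \eqref{eq:forbidden}, the following situation is impossible:
\begin{equation}\label{eq:impossible}
T^k\text{ is a translation on }H,\quad H\text{ and }T^kH\text{ are full},\quad\eta/2\le|S_k\varphi|\le2\eta\text{ on }H.
\end{equation}

By Atkinson's theorem there are a non-periodic point $x\in A_0$, whose orbit avoids the points $u_i$, and a sequence $n\to\infty$ such that $T^nx\in A_0$ and $|S_n\varphi(x)|\le\eta/2$. Let $J$ be the interior of the atom of $\cP_n$ containing $x$. For large $n$ the sequence $(n,J,x)$ is admissible.

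If $\rho\,m(\rho)$ is bounded along a subsequence, Proposition~\ref{prop:exit} gives \eqref{eq:impossible} with $k=n$ and $H=[z,z+\kappa\rho]$. So we may assume that $\rho\,m(\rho)\to\infty$. Since $\rho\to0$, this means that $q<n$ and
\begin{equation}\label{eq:hard}
p\rho\to\infty,\qquad|\delta|/\rho^2\to0.
\end{equation}
We will now obtain \eqref{eq:impossible} with $k=q$.

\step{Passing to the period.}
We have $q\to\infty$, because $T^qx-x=\delta\to0$. Let $\widetilde J\supseteq J$ be the interior of the atom of $\cP_q$ containing $x$. On $\widetilde J$, the map $T^j$ is the translation by $t_j$ for $j\le q$.

Apply Lemma~\ref{lem:chains} to $(q,\widetilde J)$. Since $|\delta|<|\widetilde J|/2$, its period $\tilde q$ divides $q$, and $\delta=(q/\tilde q)\,t_{\tilde q}$. So $|t_{\tilde q}|<|J|/2$, which forces $\tilde q=q$. Thus the numbers $t_0,\dots,t_{q-1}$ are $|\widetilde J|/2$-separated, and the multiplicity function of $(q,\widetilde J)$ is identically $1$. In particular $\rho\le|\widetilde J|\le2/q$.

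Write $n=pq+r$ with $0\le r<q$, and put $\Phi=S_q\varphi$ and $\Psi=S_r\varphi$. For $0\le l<p$, each interval $T^{lq}J=J+l\delta$ lies in an atom of $\cP_q$, and consecutive ones overlap. So they all lie in $\widetilde J$. For $y\in J$,
\begin{equation}\label{eq:decomp}
F(y)=\sum_{l=0}^{p-1}\Phi(y+l\delta)+\Psi(y+p\delta).
\end{equation}

For $y\in\widetilde J$ let $\Delta(y)=\dist(y,\partial\widetilde J)$. The points $T^jy$, $0\le j<q$, are $|\widetilde J|/2$-separated and satisfy $\|T^jy\|\ge\Delta(y)$. So the second derivative of the logarithmic part of $\Phi$ is $O(\Delta^{-2})$. Integrate this from the midpoint of $\widetilde J$ and use \eqref{eq:var}. We find a number $s_0$, depending on $n$, such that
\begin{equation}\label{eq:Phi}
|\Phi'(y)-s_0|\le C_0/\Delta(y)\quad\text{for almost every }y\in\widetilde J.
\end{equation}
By \eqref{eq:bounds} and the same separation,
\begin{equation}\label{eq:Psi}
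|\Psi(y)|\le C/\rho,\qquad|\Psi(y+\delta)-\Psi(y)|\le C\,\frac{|\delta|\log q}{\rho}=o(1)\qquad\text{if }\Delta(y)\ge\kappa\rho.
\end{equation}
The last equality uses $q\le2/\rho$ and \eqref{eq:hard}.

\step{A point where $\Phi$ is small and not steep.}
Let $J'$ be the middle third of $[z,x]$. For $y\in J'$ and $0\le l\le p+1$ we have $\Delta(y+l\delta)\ge\rho/4$. Since $|F|\le\eta$ on $[z,x]$, a telescoping sum and the intermediate value theorem give $w\in J'$ with $|F(w+\delta)-F(w)|\le C|\delta|/\rho$. By \eqref{eq:hard}, \eqref{eq:decomp} and \eqref{eq:Psi},
\[
|\Phi(w+p\delta)-\Phi(w)|\le C\,\frac{|\delta|\log q}{\rho}=o(1),\qquad
\Big|\frac1p\sum_{l=0}^{p-1}\Phi(w+l\delta)\Big|\le\frac{C}{p\rho}=o(1).
\]
Let $L\subset\widetilde J$ be the closed interval with endpoints $w$ and $w+p\delta$. Choose an affine function $\ell$ such that $\widetilde\Phi=\Phi-\ell$ takes equal values at the two ends of $L$ and has zero sum over the points $w+l\delta$, $0\le l<p$. Then $\ell=o(1)$ on $L$, and its slope $s_1$ satisfies
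\[
|s_1|\le\frac{C\log q}{p\rho}\le q\le\frac1{\Delta(y)}\qquad\text{for all }y\in\widetilde J.
\]

The function $\widetilde\Phi$ has a zero in $L$. We claim that some zero $x_1\in L$ satisfies $|s_0-s_1|\le2C_0/\Delta(x_1)$. Otherwise, by \eqref{eq:Phi}, $\widetilde\Phi$ is strictly monotone near each of its zeros in $L$, always in the same direction. It then has exactly one zero in $L$, and it cannot take equal values at the two ends of $L$. This proves the claim.

Thus $\Phi(x_1)=o(1)$. By \eqref{eq:Phi}, $|\Phi'|\le C/\Delta(x_1)$ within distance $\Delta(x_1)/2$ of $x_1$.

\step{Conclusion.}
The sequence $(q,\widetilde J,x_1)$ is admissible, and its multiplicity function is $1$, so Proposition~\ref{prop:exit} applies to it. Its exit distance $\rho_1$ is at least $\kappa\Delta(x_1)$, by the bound on $\Phi'$, and $\Delta(x_1)\ge\rho/4$. Let $H$ be the middle third of the interval given by the proposition. Then
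\[
3\eta/4\le|\Phi|\le\eta\ \text{ on }H,\qquad|H|\ge\kappa\rho_1\ge\kappa'\rho,\qquad\Delta\ge|H|\ \text{ on }H.
\]
Since $x_1\in L\subset\widetilde J$, one endpoint of $L$ is within $\Delta(x_1)$ of $x_1$. Since also $|w-x|\le\rho$, the interval $H$ lies within $C|H|$ of $x$ or of $x+p\delta$. We may assume that the same alternative holds for all $n$.

In the first case $H$ and $T^qH=H+\delta$ are full, which gives \eqref{eq:impossible}.

In the second case, recall that $T^nx=x+p\delta+t_r$ belongs to $A_0$. So $T^rH=H+t_r$ and $T^{q+r}H=H+t_r+\delta$ are full. For $y\in H$, by \eqref{eq:Psi},
\[
S_q\varphi(T^ry)=\Phi(y)+\Psi(y+\delta)-\Psi(y)=\Phi(y)+o(1).
\]
This gives \eqref{eq:impossible} for the interval $T^rH$. In both cases we have a contradiction.
\end{proof}

\section{Odd cocycles}\label{sec:odd}

In this section $T$ is symmetric and satisfies the Keane condition. The sequence $\vep_n$ is non-increasing and $\vep_n\le1/n$. So \eqref{eq:D} is equivalent to the following statement: for some $c>0$ the set
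\[
\mathcal G=\{k\in\N:\ 2^k\vep_{2^k}\ge c\}
\]
has positive upper density. In particular \eqref{eq:D} implies $\limsup n\vep_n>0$. By Boshernitzan's criterion \cite{Bo,Ve87}, a minimal IET with this property is uniquely ergodic.

\subsection{Good scales}

The following elementary facts are in the spirit of \cite{Bo}.

\begin{lemma}[Separation and density]\label{lem:sep}\leavevmode
\begin{enumerate}
\item For $0\le l\le N$, the set $T^lE_N\cup\{1\}$ is $\vep_N$-separated.
\item $|T^kx-x|\ge\vep_{2k}$ for all $x\in I$ and $k\ge1$.
\item If $\sum_{n=N_1}^{N_2}\vep_n>1$, then every orbit segment of length $N_2$ meets every atom of $\cP_{N_1}$, and every atom of $\cP_{N_2}$ has length at most $1/N_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $T^lE_N$ consists of the left endpoints of the partition $T^l\cP_N$. This proves the first assertion.

For the second, let $a\in E_k$ be the left endpoint of the atom of $\cP_k$ containing $x$. Then $T^kx-x=T^ka-a\ne0$, and both $a$ and $T^ka$ belong to $T^kE_{2k}$.

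For the third, fix an atom $W$ of $\cP_{N_1}$. Let $V_j$ be the set of points whose first visit to $W$ takes place at time $j\ge0$. These sets are disjoint, and they cover $I$ by minimality. Each $V_j$ is a union of atoms of $\cP_{N_1+j}$, and $TV_j\subseteq V_{j-1}$ for $j\ge1$. If $V_{N_2-N_1}$ were non-empty, then $V_0,\dots,V_{N_2-N_1}$ would have total measure greater than $1$. So every point visits $W$ before time $N_2-N_1$. In particular, every atom of $\cP_{N_2}$ has a translate inside $W$. Taking $W$ of length $\vep_{N_1}$ gives the last claim.
\end{proof}

\begin{lemma}[Existence of good scales]\label{lem:good}
Assume \eqref{eq:D}, and let $c$ be as above. For every $\beta>0$ there are $K\ge1$ and a set $\mathcal K\subseteq\N$ with $\sum_{k\in\mathcal K}1/k=\infty$ such that the following holds. For each $k\in\mathcal K$ and $N=2^k$ there is $N'\in[N,KN]$ such that
\[
\vep_N\ge c/N,\qquad\vep_{8N'}\ge c/(KN),
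\]
and every orbit segment of length $N'$ meets every interval of length $\beta/N$ in $I$.
\end{lemma}

\begin{proof}
List $\mathcal G$ as $k_1<k_2<\cdots$. Choose integers $L_1\geq1$ and $L_2$ with $2^{L_1}\ge3/\beta$ and $L_2>2/c$, and put $L=L_1+2L_2+3$. The intervals $[k_l,k_{l+L})$ cover each integer at most $L$ times. So the set of those $k_l$ with $k_{l+L}>k_l+M$ has upper density at most $L/M$. For large $M$, the set $\mathcal K$ of the remaining $k_l$ has positive upper density. Hence $\sum_{k\in\mathcal K}1/k=\infty$.

For $k=k_l\in\mathcal K$, put
\[
N_1=2^{k_{l+L_1}},\qquad N_2=2^{k_{l+L_1+L_2}},\qquad N'=2^{k_{l+L_1+2L_2}},\qquad K=2^M.
\]
Each $k'\in\mathcal G$ satisfies $\sum_{2^{k'-1}<n\le2^{k'}}\vep_n\ge c/2$. So the third part of Lemma~\ref{lem:sep} applies to the pairs $(N_1,N_2)$ and $(N_2,N')$. The first application shows that every interval of length $\beta/N$ contains an atom of $\cP_{N_2}$. The second shows that every orbit segment of length $N'$ meets this atom. Finally, $8N'\le2^{k_{l+L}}\le KN$, which gives the bound on $\vep_{8N'}$.
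\end{proof}

\subsection{Cancellations and oscillations along the orbit of the centre}

Let $y_j=T^j(1/2)$. No $y_j$ with $j\ge0$ is one of the points $u_i$. Indeed, suppose that $y_j$ is the first such point, say $y_j=u_i$. Then $1\le i<d$, because $T^{-1}0=u_{d-1}$. By symmetry $y_{-j}=1-u_i=Tu_{i-1}$, and this contradicts the Keane condition.

Put $r_j=\min_{0\le l<j}\|y_l\|$. Since $y_{-l-1}=\cJ y_l$, the atom of $\cP_{2j}$ containing $y_{-j}$ has length $2r_j$. Hence
\begin{equation}\label{eq:rj}
r_j\ge\vep_{2j}/2.
\end{equation}
For $|t|<r_j$ define
\[
\Gamma_j(t)=\sum_{l=0}^{j-1}\big(\varphi(y_l+t)-\varphi(y_l-t)\big).
\]
Note that $\Gamma_j(0)=0$. With $\widehat\cI(x,y)=(1-x,y)$, we have
\begin{equation}\label{eq:reflection}
T_\varphi^j\,\widehat\cI\,T_\varphi^{-j}(y_j-t,\,y)=(y_j+t,\,y+\Gamma_j(t)).
\end{equation}

\begin{proposition}[Oscillations]\label{prop:osc}
Assume \eqref{eq:D}, and let $\varphi$ have logarithmic singularities with $c_i^+\ne0$ for some $i$. There is a set $\mathcal K$ with $\sum_{k\in\mathcal K}1/k=\infty$ such that, for every sufficiently small $\eta>0$, there is $\kappa>0$ with the following property. For each large $k\in\mathcal K$ there are a set $Z_k$ of at least $2^k/4$ positive integers and numbers $\theta_j=\theta_{j,k}<r_j$, $j\in Z_k$, such that:
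\begin{enumerate}
\item the points $y_j$, $j\in Z_k$, are $\kappa2^{-k}$-separated;
\item $\kappa/(k2^k)\le\theta_j\le2^{-k}$;
\item $\eta/2\le|\Gamma_j|\le\eta$ on $[(1-\kappa)\theta_j,\theta_j]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:good} with a small $\beta\le c/4$, to be fixed below. Let $N=2^k$ with $k\in\mathcal K$ large, and put $r=\vep_{8N'}/4$. Then $c_1\le Nr\le1$, where $c_1=c/(4K)$. By Lemma~\ref{lem:sep} and \eqref{eq:rj}, the points $y_l$, $0\le l\le4N'$, are $4r$-separated, and $r_j\ge2r$ for $j\le4N'$.

\step{One close visit.}
Let $u=u_i$. There is $j_0\in[N,N+N']$ such that $y_{j_0}=u+\xi$ with $0<\xi<\beta/N$. We have $2r\le\xi\le\vep_N/4$. The interval $[u,u+\vep_N)$ lies in an atom of $T^{N/2}\cP_N$. So
\[
y_{j_0+l}=T^lu+\xi\qquad\text{for }|l|<N/2.
\]
By Lemma~\ref{lem:sep} and the Keane condition, the points $T^lu$, $|l|<N/2$, are $\vep_N$-separated. They also satisfy $\|T^lu\|\ge\vep_N$, except for $l=0$ and, when $Tu=0$, for $l=1$.

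For $0\le s<N/4$, let $\Theta(t)=\sum_{l=-s}^{s+1}\varphi_0(y_{j_0+l}+t)$. By \eqref{eq:bounds} and the definition of $c_i^+$,
\[
\Theta'''(t)=\frac{2c_i^+}{(\xi+t)^3}+O(\xi^{-2})+O(\vep_N^{-3})\qquad\text{for }|t|\le r,
\]
where the implied constants do not depend on $\beta$. Since $\vep_N\ge c/N$ and $\xi<\beta/N$, we can fix $\beta$ so small that, for large $N$, $\Theta'''$ has constant sign and $|\Theta'''|\ge N^3$ on $[-r,r]$.

Put $j=j_0-s$ and $j'=j_0+s+2$. By \eqref{eq:var},
\[
\Gamma_{j'}(t)-\Gamma_j(t)=\Theta(t)-\Theta(-t)+(\text{a linear function})+O(r)\qquad\text{on }[0,r].
\]
So the third finite difference of $\Gamma_{j'}-\Gamma_j$ on $[0,r]$, with step $r/3$, has absolute value at least $2(c_1/3)^3-O(r)$. Hence, for large $k$, one of $|\Gamma_j|$ and $|\Gamma_{j'}|$ reaches the value $\eta_0=(c_1/3)^3/16$ on $[0,r]$. Letting $s$ vary, we obtain a set $Z_k\subseteq[1,4N']$ of at least $N/4$ indices $j$ with $\max_{[0,r]}|\Gamma_j|\ge\eta_0$. It satisfies the first assertion.

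\step{The first exit.}
Let $\eta<\eta_0$. For $j\in Z_k$, let $\theta_j\in(0,r]$ be the first point at which $|\Gamma_j|=\eta$. By \eqref{eq:bounds} and separation, $|\Gamma_j'|\le Cr^{-1}\log N\le Ck2^k$ on $[0,r]$. This gives the second assertion.

By \eqref{eq:bounds} and \eqref{eq:var}, the oscillation of $\Gamma_j'$ on $[0,\theta_j]$ is at most $C\theta_j/r^2+C\le C/\theta_j$. Its mean value there is $\pm\eta/\theta_j$. So $|\Gamma_j'|\le C/\theta_j$ on $[0,\theta_j]$, which gives the third assertion.
\end{proof}

\subsection{Final arguments for odd cocycles}

\begin{proof}[Proof of the ergodicity statement in Theorem~\ref{thm:odd}]
Since $\varphi$ is odd, $\widehat\cI\,T_\varphi$ is an involution. So $\widehat\cI\,T_\varphi\,\widehat\cI=T_\varphi^{-1}$, and the maps $T_\varphi$ and $\widehat\cI$ generate an action of the infinite dihedral group. We first show that this action is ergodic.

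Suppose that it is not. Choose $\eta$ small enough for both Lemma~\ref{lem:forbidden} and Proposition~\ref{prop:osc}. For large $k\in\mathcal K$, let $\Omega_k$ be the union of the balls of radius $\varrho_k=\kappa/(k2^k)$ centred at the points $y_j$, $j\in Z_k$. Its measure is comparable to $1/k$. For $l>k$, each ball of $\Omega_k$ meets at most $C(2^l\varrho_k+1)$ balls of $\Omega_l$. Hence
\[
|\Omega_k\cap\Omega_l|\le C\,2^k(2^l\varrho_k+1)\varrho_l\le C\Big(\frac1{kl}+\frac{2^{k-l}}{l}\Big).
\]
So $\sum|\Omega_k|=\infty$ and $\sum_{k,l\le M}|\Omega_k\cap\Omega_l|\le C\big(\sum_{k\le M}|\Omega_k|\big)^2$ for large $M$. By the Kochen--Stone form of the Borel--Cantelli lemma \cite{KoSt}, $\limsup\Omega_k$ has positive measure.

Choose $A\subseteq\limsup\Omega_k$ satisfying \eqref{eq:forbidden}, and let $x\in A$ be a density point. For infinitely many $k$ there is $j\in Z_k$ with $|x-y_j|\le\theta_j$. Along this sequence, the density of $A$ in $[y_j-\theta_j,y_j+\theta_j]$ tends to $1$. So eventually there is $t\in[(1-\kappa)\theta_j,\theta_j]$ with $y_j-t\in A$ and $y_j+t\in A$. By \eqref{eq:reflection}, this contradicts \eqref{eq:forbidden}. Thus the dihedral action is ergodic.

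Now suppose that $T_\varphi$ has an invariant set $Y$ that is neither null nor conull. The sets $Y\cap\widehat\cI Y$ and $Y\cup\widehat\cI Y$ are invariant under the dihedral group, so $\widehat\cI Y=Y^c$. This holds for every such $Y$. Applying it to intersections, we see that $Y$ and $Y^c$ are the only such sets. Every vertical translation of $I\times\R$ commutes with $T_\varphi$, so it permutes $Y$ and $Y^c$. Every vertical translation is the square of another one, so all of them preserve $Y$. Then $Y=Y_0\times\R$, which contradicts the ergodicity of $T$.
\end{proof}

\subsection{Size of the exceptional set}

\begin{proof}[Proof of the remaining statements in Theorem~\ref{thm:odd}]
The Keane condition fails only on a countable union of hyperplanes, so we assume it. Let $\mathcal T$ be the open cone of suspension data $\tau\in\R^d$ for the symmetric permutation. Let $X=X(\lambda,\tau)$ be the associated translation surface, on which $T$ is a return map of the vertical flow (see \cite{Yo}). Put
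\[
g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad h_s=\begin{pmatrix}1&s\\0&1\end{pmatrix}.
\]
Then $h_sX(\lambda,\tau)=X(\lambda+s\tau,\tau)$ as long as $\lambda+s\tau$ has positive entries.

Each endpoint of an atom of $\cP_n$ is joined to a singular point of $X$ by a vertical path of length at most $Cn$. So the shortest atom gives a path between singular points that consists of a horizontal segment of length $\vep_n$ and two such vertical paths. This path has non-zero holonomy. Hence $g_tX$ has a saddle connection of length at most $e^t\vep_n+2Ce^{-t}n$.

Suppose that all saddle connections of $g_tX$ have length at least $\sigma$, with $t$ large. Take the largest $n=2^k$ with $n\le\sigma e^t/(4C)$. Then $\vep_n\ge\sigma e^{-t}/2$, so $n\vep_n\ge\sigma^2/(16C)$. It follows that if \eqref{eq:D} fails, then $g_tX$ is \emph{divergent on average}: the proportion of time it spends in any compact subset of the stratum tends to zero. The flow $g_t$ preserves a finite measure in the Lebesgue class \cite{Ma,Ve82}. By Birkhoff's theorem, \eqref{eq:D} therefore holds for almost every $\lambda$.

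Let $d\ge4$, and let $\mathcal E\subseteq\R_{>0}^d$ be the Borel cone of Keane length vectors for which \eqref{eq:D} fails. By \cite{AAEKMU}, for every translation surface $X$, the set of $s$ such that $g_th_sX$ is divergent on average has Hausdorff dimension at most $1/2$. So every line with direction in $\mathcal T$ meets $\mathcal E$ in a set of dimension at most $1/2$.

The slicing theorem \cite[Chapter 10]{Mat} says that if a Borel set in $\R^d$ has dimension greater than $\alpha>d-1$, then in almost every direction some line meets it in a set of dimension at least $\alpha-(d-1)$. Since $\mathcal T$ is open, we get $\dim\mathcal E\le d-\frac12$. Thus the intersection of $\mathcal E$ with the simplex has dimension at most $d-\frac32$.

Conversely, our hypotheses fail for every IET that is not uniquely ergodic. The symmetric IETs with this property form a set of dimension $d-\frac32$, by \cite{AC} for $d=4$ and by \cite{CM} for $d\ge5$.
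\end{proof}

\section{Construction of logarithmic coboundaries}\label{sec:cob}

Fix $d\ge3$ and constants $C_i^\pm$ as in Theorem~\ref{thm:cob}. All IETs in this section are symmetric. By the \emph{odd case} we mean the case in which $C_i^-=-C_i^+$ for all $i$.

\subsection{Construction of the base dynamics}

Let $\mathbf n\in\N^d$ have positive entries with sum $q$. The IET with lengths $\lambda=\mathbf n/q$ acts on the \emph{floors} $[j/q,(j+1)/q)$, $0\le j<q$, by a permutation $\sigma$. We call $\mathbf n$ \emph{cyclic} if $\sigma$ is a single cycle. For example, $\mathbf n^0=(2,\dots,2,1)$ is cyclic, with cycle
\[
0,\ 2d-3,\ 2,\ 2d-5,\ 4,\ \dots,\ 2d-4,\ 1,\ 2d-2.
\]
The floors with left endpoints $u_1,\dots,u_{d-1}$ are called \emph{marked}. They cut the cycle into $d-1$ arcs. Let $L_i$ be the length of the arc that ends at the floor of $u_i$.

\begin{lemma}[Lengthening one connection]\label{lem:cyclic}
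Let $\mathbf n$ be cyclic, let $1\le i<d$, and put $b=qu_i$. There is $\mathbf v\in\Z_{\ge0}^d$ such that, for all $N\ge2$, the vector $\mathbf n'=N\mathbf n+\mathbf v$ is cyclic, with sum $q'=Nq+e$ for a fixed $e\in[1,q-1]$. Moreover:
\begin{enumerate}
\item The new floors can be labelled by pairs $(j,l)$, with $0\le j<q$ and $0\le l\le N$, so that the floor $(j,l)$ lies within $O(1/N)$ of $(j+l/N)/q$, and the new cycle is
\[
(b,0),(\sigma b,0),\dots,(\sigma^{q-1}b,0),\ (b,1),\dots,(\sigma^{q-1}b,N-1),\ (b,N),\dots,(\sigma^{e-1}b,N).
\]
\item $L_i$ increases by $q'-q$, and the other lengths $L_{i'}$ do not change.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $e$ by $\sigma^eb=b-1$. Put $N_j=N+1$ for $j\in\{b,\sigma b,\dots,\sigma^{e-1}b\}$, and $N_j=N$ otherwise. Replace the $j$-th floor by a block of $N_j$ consecutive new floors $(j,0),\dots,(j,N_j-1)$. This defines $\mathbf n'$, and it gives the position of $(j,l)$.

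The new IET rearranges the blocks in the order prescribed by $\sigma$. The block that lands in the $j$-th place has size $N_{\sigma^{-1}j}$. This equals $N_j$, except that it is $N_j+1$ for $j=b-1$ and $N_j-1$ for $j=b$. So the places coincide with the blocks, except that the floor $(b,0)$ belongs to place $b-1$. Therefore $(j,l)\mapsto(\sigma j,l)$, with the exceptions
\[
(\sigma^{-1}b,l)\mapsto(b,l+1)\qquad\text{and}\qquad(\sigma^{e-1}b,N)\mapsto(b,0).
\]
This gives the stated cycle. The new marked floors are the floors $(j,0)$ with $j$ marked, which gives the second assertion.
\end{proof}

\subsection{Construction of the cocycles}

Fix $r_0=1/(4d)$. All length vectors below will have entries greater than $r_0$, as $\mathbf n^0/(2d-1)$ does. Fix a smooth function $\chi$ on $(0,\infty)$ that equals $\log t$ near $0$ and vanishes for $t\ge r_0$. For $\gamma=(\gamma_1,\dots,\gamma_d)\in C^\infty([0,1])^d$, define
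\[
\varphi_{\lambda,\gamma}(x)=C_i^+\chi(x-u_{i-1})+C_i^-\chi(u_i-x)+\gamma_i\Big(\frac{x-u_{i-1}}{\lambda_i}\Big),\qquad x\in I_i.
\]
We write $g_{\lambda,\gamma}$ for the last term.

Let $\Pi_qf(x)=\sum_{j=0}^{q-1}f(x+j/q\bmod1)$. If $\mathbf n$ is cyclic, then $S_qf=\Pi_qf$, so $f$ is a coboundary if and only if $\Pi_qf=0$. In that case the transfer function can be prescribed arbitrarily on one floor. All the points $u_i$ lie in $\frac1q\Z$, and $\sum C_i^+=\sum C_i^-=0$. Hence the singular terms cancel:
\begin{equation}\label{eq:periodize}
\Pi_q\varphi_{\lambda,\gamma}=\Pi_qg_{\lambda,\gamma}.
\end{equation}
This is the only place where resonance is used.

\begin{definition}[Stages]
A \emph{stage} is a triple $(\mathbf n,\gamma,h)$ such that $\mathbf n$ is cyclic, each $\gamma_i$ has compact support in $(0,1)$, the function $h$ is smooth on the interior of each floor, and $\varphi_{\lambda,\gamma}=h\circ T-h$. In the odd case we also require that $\varphi_{\lambda,\gamma}$ is odd and that $h\circ\cI=h$.
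\end{definition}

If an odd cocycle equals $h\circ T-h$, then $h\circ\cI$ is also a transfer function for it. Indeed, $\cI T=\cJ$ and $\cI=T\cJ$, so
\[
h\circ\cI\circ T-h\circ\cI=-(h\circ T-h)\circ\cJ=h\circ T-h.
\]
Thus a transfer function can always be replaced by $\frac12(h+h\circ\cI)$. By \eqref{eq:periodize}, there is a stage $(\mathbf n^0,0,h_0)$.

\begin{proposition}[Inductive step]\label{prop:step}
Let $(\mathbf n,\gamma,h)$ be a stage, and let $1\le i<d$, $\epsilon>0$ and $s\in\N$. There are arbitrarily large $N$ for which the vector $\mathbf n'$ of Lemma~\ref{lem:cyclic} belongs to a stage $(\mathbf n',\gamma',h')$ such that $\|\gamma'-\gamma\|_{C^s}<\epsilon$ and $|h'-h|<\epsilon$ off a set of measure at most $\epsilon$.
\end{proposition}

\begin{proof}
Let $T_N$ be the IET with lengths $\lambda'=\mathbf n'/q'=\lambda+O(1/N)$. The constants below may depend on the given stage, but not on $N$.

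\step{Making the cocycle a coboundary.}
The functions $g_N=g_{\lambda',\gamma}$ are smooth on the circle and bounded in every $C^k$ norm. By \eqref{eq:periodize} we have $\int g_{\lambda,\gamma}=0$, so $\int g_N=O(1/N)$. Fix a non-zero, non-negative function in $C_c^\infty(0,1)$ that is symmetric about $1/2$. Let $\vartheta_N$ be its affine copy on the first interval of $T_N$.

By the decay of Fourier coefficients, $\Pi_{q'}g_N/q'$ and $\Pi_{q'}\vartheta_N/q'$ differ from $\int g_N$ and $\int\vartheta_N$ by $O(1/N)$ in every $C^k$ norm. So the last term in
\[
\varphi_N=\varphi_{\lambda',\gamma}-\vartheta_N\,\frac{\Pi_{q'}g_N}{\Pi_{q'}\vartheta_N}
\]
is $O(1/N)$ in every $C^k$ norm. By \eqref{eq:periodize}, $\Pi_{q'}\varphi_N=0$.

The reflection of each interval of $T_N$ acts on $\R/\frac1{q'}\Z$ as $x\mapsto-x$. So, in the odd case, $\Pi_{q'}g_N$ is an odd function and $\Pi_{q'}\vartheta_N$ is an even function. Thus $\varphi_N$ is odd in that case.

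Let $h_N$ be the solution of $\varphi_N=h_N\circ T_N-h_N$ that equals $h$ on the new floor $(b,\lfloor N/2\rfloor)$. It is smooth on the interior of each new floor.

\step{The limit of the transfer functions.}
The difference $w_N=h_N-h$ satisfies
\[
w_N\circ T_N-w_N=\varphi_N-\varphi_{\lambda,\gamma}+h\circ T-h\circ T_N.
\]
The right-hand side is $O(1/N)$ in the $C^1$ norm on compact subsets of the interiors of the old floors.

Fix $\alpha\in(0,\frac12)$. For large $N$, the new floors $(j,l)$ with $\alpha\le l/N\le1-\alpha$ lie in one such compact set. By Lemma~\ref{lem:cyclic} they form a segment of the new cycle. This segment has length $O(N)$ and contains the floor on which $w_N=0$. So $w_N$ has bounded derivative on each of these floors, and it changes by $O(1/N)$ at each step along the segment.

Let $W_N(l/N)$ be the value of $w_N$ at the midpoint of the floor $(b,l)$, and interpolate linearly. The functions $W_N$ are uniformly bounded and uniformly Lipschitz on compact subsets of $(0,1)$. On the floors above we have $w_N(x)=W_N(\{qx\})+O(1/N)$, where $\{\cdot\}$ is the fractional part. By the Arzel\`a--Ascoli theorem there is a continuous function $W$ on $(0,1)$ such that, along a subsequence,
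\[
h_N-h\longrightarrow W(\{qx\})\quad\text{in measure}.
\]
In the odd case we replace $h_N$ by $\frac12(h_N+h_N\circ\cI)$. The same convergence then holds with a function $W$ satisfying $W(1-t)=W(t)$.

\step{Removing the limit.}
Choose $\widetilde W\in C_c^\infty(0,1)$, symmetric in the odd case, such that $|\widetilde W-W|<\epsilon/2$ off a set of measure $\epsilon/2$. Put $\omega(x)=\widetilde W(\{qx\})$. This function is smooth, has period $1/q$, and vanishes near $\frac1q\Z$.

The translations defining $T_N$ are within $O(1/N)$ of $\frac1q\Z$. So $\omega\circ T_N-\omega$ is $O(1/N)$ in the $C^s$ norm on each interval of $T_N$, and it vanishes near the ends of these intervals. In the odd case $\omega\circ\cI=\omega$, so $\omega\circ T_N-\omega$ is an odd cocycle.

Define $h'$ and $\gamma'$ by
\[
h'=h_N-\omega,\qquad\varphi_{\lambda',\gamma'}=\varphi_N-(\omega\circ T_N-\omega).
\]
For all large $N$ in the subsequence, this is a stage with the required properties.
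\end{proof}

\subsection{Final arguments for the counterexamples}

\begin{proof}[Proof of Theorem~\ref{thm:cob}]
Starting from $(\mathbf n^0,0,h_0)$, apply Proposition~\ref{prop:step} repeatedly. At the $k$-th step take $\epsilon=2^{-k}$ and $s=k$, and let $i$ run periodically through $1,\dots,d-1$. We obtain stages $(\mathbf n^k,\gamma^k,h_k)$, with periods $q_k$, length vectors $\lambda^k$ and IETs $T_k$. The $\gamma^k$ converge in $C^\infty$ to some $\gamma$, and the $h_k$ converge in measure to some $h$. By Lemma~\ref{lem:cyclic}, the length $L^k$ of the shortest arc of $T_k$ tends to infinity.

For $T_k$, none of the points $T_k^mu_i$, with $1\le m<L^k$ and $1\le i<d$, is a discontinuity. This property persists under small changes of the lengths. Indeed, each of these points is interior to an exchanged interval, except for $T_ku_{d-1}=0$, and that identity holds for all lengths.

So there is a closed neighbourhood $U_k$ of $\lambda^k$, of diameter at most $q_k^{-3}$, on which this property holds and all entries exceed $r_0$. By taking $N$ large at each step, we arrange that $U_{k+1}\subseteq U_k$. Then $\lambda^k$ converges to a vector $\lambda\in\bigcap_kU_k$. The IET $T$ with lengths $\lambda$ satisfies the Keane condition.

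The discontinuities and translations of $T$ and $T_k$ differ by $O(q_k^{-3})$. Remove an interval of length $Cq_k^{-2}$ from each end of one floor of $T_k$. The first $q_k$ iterates of the remaining interval under $T$ are translates of it, one inside each floor. So a $T$-invariant set has the same density in all floors of $T_k$, up to $O(1/q_k)$. By the Lebesgue density theorem it is null or conull. Thus $T$ is ergodic.

Let $\varphi=\varphi_{\lambda,\gamma}$. It has the required form, and it is odd in the odd case. Its mean is $\lim_k\int\varphi_{\lambda^k,\gamma^k}=0$. We have $\varphi_{\lambda^k,\gamma^k}\to\varphi$ and $T_k\to T$ almost everywhere. Since all the maps $T_k$ preserve Lebesgue measure, Lusin's theorem gives $h_k\circ T_k\to h\circ T$ in measure. Passing to the limit in $\varphi_{\lambda^k,\gamma^k}=h_k\circ T_k-h_k$ gives $\varphi=h\circ T-h$. The non-constant function $y-h(x)$ is then $T_\varphi$-invariant.
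\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:iff}]
The second statement implies the first by Theorem~\ref{thm:main}. Conversely, suppose that $V^+$ and $V^-$ are both resonant. Repeating the two vanishing sums, we may assume that they have the same number $d-1\ge2$ of terms. Write them as $\sum_iv_i^+=\sum_iv_i^-=0$ with $v_i^\pm\in V^\pm$. Apply Theorem~\ref{thm:cob} with
\[
C^+=(0,v_1^+,\dots,v_{d-1}^+),\qquad C^-=(v_1^-,\dots,v_{d-1}^-,0).
\]
Then $c_i^\pm=v_i^\pm$ for all $i$, and $T_\varphi$ is not ergodic.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AAEKMU} H. Al-Saqban, P. Apisa, A. Erchenko, O. Khalil, S. Mirzadeh and C. Uyanik, Exceptional directions for the Teichm\"uller geodesic flow and Hausdorff dimension, \emph{J. Eur. Math. Soc.} 23 (2021), 1423--1476.

\bibitem{AK} D. V. Anosov and A. B. Katok, New examples in smooth ergodic theory. Ergodic diffeomorphisms, \emph{Trans. Moscow Math. Soc.} 23 (1970), 1--35.

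\bibitem{AC} J. S. Athreya and J. Chaika, The Hausdorff dimension of non-uniquely ergodic directions in $\mathcal H(2)$ is almost everywhere $1/2$, \emph{Geom. Topol.} 19 (2015), 3537--3563.

\bibitem{At} G. Atkinson, Recurrence of co-cycles and random walks, \emph{J. London Math. Soc. (2)} 13 (1976), 486--488.

\bibitem{BFT} P. Berk, K. Fr\k{a}czek and F. Trujillo, On the ergodicity of anti-symmetric skew products with singularities and its applications, arXiv:2412.21067.

\bibitem{BTU} P. Berk, F. Trujillo and C. Ulcigrai, Ergodicity of explicit logarithmic cocycles over IETs, arXiv:2210.16343.

\bibitem{BTW} P. Berk, F. Trujillo and H. Wu, Ergodic properties of infinite extension of symmetric interval exchange transformations, arXiv:2409.12168.

\bibitem{Bo} M. Boshernitzan, A condition for minimal interval exchange maps to be uniquely ergodic, \emph{Duke Math. J.} 52 (1985), 723--752.

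\bibitem{CFKU} J. Chaika, K. Fr\k{a}czek, A. Kanigowski and C. Ulcigrai, Singularity of the spectrum for smooth area-preserving flows in genus two and translation surfaces well approximated by cylinders, \emph{Comm. Math. Phys.} 381 (2021), 1369--1407.

\bibitem{CM} J. Chaika and H. Masur, The set of non-uniquely ergodic $d$-IETs has Hausdorff codimension $1/2$, \emph{Invent. Math.} 222 (2020), 749--832.

\bibitem{FL} B. Fayad and M. Lema\'nczyk, On the ergodicity of cylindrical transformations given by the logarithm, \emph{Mosc. Math. J.} 6 (2006), 657--672.

\bibitem{FrLe} K. Fr\k{a}czek and M. Lema\'nczyk, On symmetric logarithm and some old examples in smooth ergodic theory, \emph{Fund. Math.} 180 (2003), 241--255.

\bibitem{FU1} K. Fr\k{a}czek and C. Ulcigrai, Ergodic properties of infinite extensions of area-preserving flows, \emph{Math. Ann.} 354 (2012), 1289--1367.

\bibitem{FU2} K. Fr\k{a}czek and C. Ulcigrai, On the asymptotic growth of Birkhoff integrals for locally Hamiltonian flows and ergodicity of their extensions, arXiv:2112.05939.

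\bibitem{KOZ} A. Kanigowski, A. Okunev and R. Zelada, Weak mixing for area preserving flows on surfaces, arXiv:2602.15719.

\bibitem{KS} A. B. Katok and A. M. Stepin, Approximations in ergodic theory, \emph{Russian Math. Surveys} 22 (1967), no. 5, 77--102.

\bibitem{Ke} M. Keane, Interval exchange transformations, \emph{Math. Z.} 141 (1975), 25--31.

\bibitem{KoSt} S. Kochen and C. Stone, A note on the Borel--Cantelli lemma, \emph{Illinois J. Math.} 8 (1964), 248--251.

\bibitem{Ma} H. Masur, Interval exchange transformations and measured foliations, \emph{Ann. of Math.} 115 (1982), 169--200.

\bibitem{Mat} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.

\bibitem{Sch} K. Schmidt, \emph{Cocycles on Ergodic Transformation Groups}, Macmillan Lectures in Mathematics 1, Macmillan of India, 1977.

\bibitem{Ve82} W. A. Veech, Gauss measures for transformations on the space of interval exchange maps, \emph{Ann. of Math.} 115 (1982), 201--242.

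\bibitem{Ve87} W. A. Veech, Boshernitzan's criterion for unique ergodicity of an interval exchange transformation, \emph{Ergodic Theory Dynam. Systems} 7 (1987), 149--153.

\bibitem{Yo} J.-C. Yoccoz, Interval exchange maps and translation surfaces, in \emph{Homogeneous Flows, Moduli Spaces and Arithmetic}, Clay Math. Proc. 10, Amer. Math. Soc., 2010, 1--69.

\end{thebibliography}

\end{document}
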